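\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tail}{\operatorname{tail}}
\newcommand{\head}{\operatorname{head}}
\newcommand{\ATSP}{\mathrm{ATSP}}
\newcommand{\STSP}{\mathrm{STSP}}
\newcommand{\QTSP}{\mathrm{QTSP}}
\newcommand{\STAB}{\mathrm{STAB}}

\title{The Chv\'atal Rank of Linear and Semidefinite Relaxations of the Traveling Salesman and Stable Set Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

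\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor, how many rounds of Chv\'atal-Gomory cuts are needed to reach the traveling salesman polytope. For $n$ cities, the subtour relaxation has Chv\'atal rank $\Theta(n^3)$. The previous bounds were $\Omega(n)$ and $O(n^4)$. Semidefinite constraints do not change the answer: the rank is $\Theta(n^3)$ for every semidefinite relaxation of size at most $2^{n^{1/4}}$, even after adding all valid inequalities with coefficients up to $2^{\kappa n^2}$, where $\kappa>0$ is a constant. For the quadratic traveling salesman problem the rank is $\Theta(n^4)$, in particular for the integer semidefinite formulations of De Meijer and Sotirov. For the stable set problem on $n$ vertices the worst-case rank is $\Theta(n^2)$, also when one starts from the theta body.
\end{abstract}

\section{Introduction}

An integer semidefinite program (ISDP) asks for a best integer point in a spectrahedron:
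\[
\sup\ b^\top x\quad\text{s.t.}\quad C-\sum_{i=1}^D A_ix_i\succeq 0,\quad x\in\Z^D .
\]
Such programs give compact models of combinatorial problems whose natural linear models are exponentially large. For example, Cvetkovi\'c et al.~\cite{CCK} replace all subtour elimination constraints of the traveling salesman problem (TSP) by one linear matrix inequality.

The classical way to pass from a relaxation to its integer hull is the procedure of Gomory~\cite{Gomory} and Chv\'atal~\cite{Chvatal}. The number of rounds that it takes is the Chv\'atal rank, which Chv\'atal proposed as a measure of the complexity of a combinatorial problem. \c{C}ezik and Iyengar~\cite{CI} extend Chv\'atal-Gomory (CG) cuts to conic programs, and the results of Dadush et al.~\cite{DDV} imply that every compact convex set has finite rank. De Meijer and Sotirov~\cite{DMS} develop the procedure for spectrahedra. They apply it to two ISDP formulations of the quadratic traveling salesman problem (QTSP) and obtain several known families of inequalities as (strengthened) CG cuts. Wei et al.~\cite{WXY} determine when one round suffices for the basic semidefinite relaxation of integer quadratic programming.

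The worst-case rank of a polytope in $[0,1]^D$ is now known. Bockmayr et al.~\cite{BEHS} give the first polynomial upper bound, and Eisenbrand and Schulz~\cite{ES} improve it to $O(D^2\log D)$. Rothvo\ss\ and Sanit\`a~\cite{RS} construct a polytope of rank $\Omega(D^2)$ from a semi-random knapsack polytope and one fractional point. Del Pia~\cite{DelPia} recently proved the matching bound $O(D^2)$.

Much less is known about the relaxations that are used in combinatorial optimization. In 1989, Chv\'atal, Cook and Hartmann~\cite{CCH} proved that the subtour relaxation on $n$ cities has rank $\Omega(n)$, and they gave lower bounds for the stable set problem and several other problems. To our knowledge, no superlinear bound for the TSP or the stable set problem has been found since. Cook and Dash~\cite{CD} show that $\Theta(n)$ rounds are necessary and sufficient for the TSP if the semidefinite Lov\'asz-Schrijver operator is applied together with CG cuts in every round. This leaves two questions. What is the Chv\'atal rank of these problems, and can it be lowered by starting from a good semidefinite formulation?

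\subsection{Main results and outline}

We answer both questions. Table~\ref{tab} lists the ranks, and Theorem~\ref{thm:main} is the precise statement. The upper bounds hold for all relaxations. The lower bounds hold for all relaxations with a semidefinite description of size at most $2^{n^{1/4}}$, where auxiliary continuous variables are allowed. They remain true if one adds any number of valid inequalities whose coefficients are not extremely large.

\begin{table}[h]
\centering
\begin{tabular}{lccc}
\toprule
Problem on $n$ nodes & Lower bound \cite{CCH} & Upper bound \cite{DelPia} & This paper\\
\midrule
Stable set (worst case) & $\Omega(n)$ & $O(n^2)$ & $\Theta(n^2)$\\
TSP (symmetric or asymmetric) & $\Omega(n)$ & $O(n^4)$ & $\Theta(n^3)$\\
QTSP & -- & $O(n^6)$ & $\Theta(n^4)$\\
\bottomrule
\end{tabular}
\caption{Chv\'atal ranks. The bounds of \cite{CCH} concern the standard linear relaxations.}\label{tab}
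\end{table}

The lower bounds are the main contribution. Following Rothvo\ss\ and Sanit\`a~\cite{RS}, we track a point that approaches the integer hull slowly, because the normal vector that separates it has no good integer approximations. The difficulty is to find such a normal vector in a prescribed polytope. For the TSP it must have entries with $\Omega(n^2)$ bits, although there are only $n$ cities with which to enforce it.

We use three ideas. First, we construct a polytope $\Pi$ from the binary expansions of the reciprocals of many primes. A vertex of $\Pi$ involves only one prime and can be checked by a formula of linear size. Second, we show that the auxiliary variables of such a formula can be averaged out with denominator six, so that CG cuts gain only a constant factor from them. Third, we store the expansions of all the primes in the arcs of one digraph on $O(n)$ nodes. To treat all semidefinite relaxations at once, we also use the size lower bound of Kothari and Lin~\cite{KL}, which strengthens that of Lee et al.~\cite{LRS}. The results for the standard linear relaxations do not depend on it.

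Section~\ref{sec:upper} recalls the CG procedure and proves the upper bounds. Section~\ref{sec:core} introduces $\Pi$ and derives a general lower bound. In Section~\ref{sec:embed} we embed $\Pi$ in the stable set, TSP and QTSP polytopes, and Section~\ref{sec:main} combines these results.

\subsection{Notation}

We write $[n]=\{1,\dots,n\}$ and $s+[n]=\{s+1,\dots,s+n\}$. The all-ones vector is $\one$, and $z(I)=\sum_{k\in I}z_k$. The fractional part of a real number $\theta$ is $\{\theta\}$, and its distance to the nearest integer is $\|\theta\|_\Z$. An affine map is \emph{integral} if all its coefficients are integers. A set has \emph{size} at most $N$ if it is a linear image of the intersection of an affine subspace with the cone of positive semidefinite matrices of order $N$.

The polytopes $\ATSP_n$ and $\STSP_n$ are the convex hulls of the incidence vectors $x$ of the tours (Hamiltonian cycles) in the complete directed and undirected graph on $n$ nodes. The polytope $\QTSP_n$ is the convex hull of the vectors $(x,y)$, where $x$ is a directed tour and $y(i,j,k)=x(i,j)x(j,k)$ for distinct nodes $i,j,k$. We call $(i,j,k)$ a \emph{2-arc}. The stable set polytope of a graph $G$ is $\STAB(G)$.

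\section{The Chv\'atal-Gomory procedure in the unit cube}\label{sec:upper}

In this section we bound the rank of a convex set in terms of its dimension and the number of ones in its integer points. We first recall the definitions.

\subsection{The Chv\'atal-Gomory procedure}

Let $P\subseteq\R^D$ be compact and convex, and let $P_I$ be the convex hull of $P\cap\Z^D$. If $c\in\Z^D$ and $c^\top x\le h$ is valid for $P$, then $c^\top x\le\lfloor h\rfloor$ is a \emph{CG cut}. The points that satisfy all CG cuts form the closure $P^{(1)}$. We put $P^{(0)}=P$ and $P^{(k)}=(P^{(k-1)})^{(1)}$. The \emph{Chv\'atal rank} of $P$ is the least $k$ with $P^{(k)}=P_I$.

\begin{proposition}[\cite{DDV}, {\cite[Section 23.1]{Schrijver}}]\label{prop:basic}
The closure of a compact convex set is a rational polytope. If $F$ is a face of a rational polytope $P$, then $F^{(k)}=P^{(k)}\cap F$ for all $k$.
\end{proposition}

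\begin{definition}
A \emph{relaxation} of a 0/1 polytope $T\subseteq\R^D$ is a compact convex set $P\subseteq[0,1]^D$ with $P_I=T$. For $\ATSP_n$ and $\STSP_n$ we also require that the coordinates sum to $n$ on $P$, and for $\QTSP_n$ that they sum to $2n$.
\end{definition}

The last requirement follows from the usual degree and coupling equations. If $P$ is given as a projection, then the auxiliary variables are continuous and do not appear in the cuts.

\subsection{An upper bound on the Chv\'atal rank}

We follow the induction of Eisenbrand and Schulz~\cite{ES}, with bit scaling replaced by simultaneous Diophantine approximation. This possibility is suggested in \cite{RS}, and the case $s=D$ of Theorem~\ref{thm:upper} below is the theorem of Del Pia~\cite{DelPia}.

\begin{lemma}\label{lem:approx}
Let $0\ne c\in\Z^D$, and let $J$ be the least integer with $4^J\ge2\|c\|_\infty$. There are integer vectors $a_0=0,a_1,\dots,a_J=c$ and numbers $\tau_i>0$ such that $\epsilon_i:=\|a_i-\tau_ia_{i-1}\|_\infty$ satisfies $\epsilon_i\le9/2$ and $\sum_{i=1}^J\epsilon_i\le32D$.
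\end{lemma}

\begin{proof}
Let $\theta=4^{-J}c$. For $0<i<J$, choose $\lambda_i\in[\frac23 4^i,\frac43 4^i]$ and $a_i\in\Z^D$ to minimize $\delta_i:=\|a_i-\lambda_i\theta\|_\infty$. Put $\lambda_0=1$ and $\lambda_J=4^J$, and define $\delta_0,\delta_J$ by the same formula. Then all $\delta_i\le1/2$ and $\delta_J=0$. With $\tau_i=\lambda_i/\lambda_{i-1}\le8$ we have $\epsilon_i\le\delta_i+8\delta_{i-1}$.

For a positive integer $h$, let $I=\{0<i<J:\delta_i>2^{-h}\}$. Consider the points $\sum_{i\in I'}4^i\theta$ modulo $\Z^D$, for $I'\subseteq I$. Two of them differ by $\pm\lambda\theta$ with $\lambda\in[\frac23 4^i,\frac43 4^i]$, where $i$ is the largest index at which the two subsets differ. Hence they lie in different cells when $[0,1)^D$ is divided into cubes of side $2^{-h}$. This gives $|I|\le hD$, and so $\sum_{0<i<J}\delta_i\le\sum_{h\ge1}2^{-h}(h+1)D=3D$. Therefore $\sum_i\epsilon_i\le9(3D+1/2)\le32D$.
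\end{proof}

\begin{theorem}\label{thm:upper}
Let $s$ be a positive integer. Every compact convex set $P\subseteq\{x\in[0,1]^D:\one^\top x\le s\}$ has Chv\'atal rank $O(Ds)$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:basic}, we may assume that $P$ is a rational polytope. A \emph{branch} of depth $j$ is a face $B$ of $P$ obtained by fixing $x_1,\dots,x_j$ to values in $\{0,1\}$. Fixing also $x_{j+1}$ gives its two children. A vector $a\in\Z^D$ is \emph{settled} on $B$ at time $k$ if it has the same maximum over $B^{(k)}$ and $B_I$, where $\max\emptyset=-\infty$.

If both children of $B$ are empty at time $k$, then $0<x_{j+1}<1$ on $B^{(k)}$, so $B^{(k+1)}=\emptyset$. Thus a branch without integer points is empty at time $D$. We may therefore assume $P_I\neq\emptyset$.

We use the following step from \cite{ES}. Let $B_I\ne\emptyset$ and $\alpha=\max_{B_I}a^\top x$. Suppose that at time $k$ the vector $a$ is settled on both children and that $a^\top x\le\alpha+w$ on $B^{(k)}$. Then $a$ is settled on $B$ at time $k+1+2\lfloor w\rfloor$. Indeed, after one round we have $a^\top x\le\beta$ with $\beta=\alpha+\lfloor w\rfloor$. If $\beta>\alpha$, then $0<x_{j+1}<1$ on the face where $a^\top x=\beta$, so the next round removes this face. The round after that yields $a^\top x\le\beta-1$, and we repeat.

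By Cramer's rule, $P_I$ is described by inequalities whose coefficients are, up to sign, subdeterminants of the matrix with rows $(x^\top,1)$, $x\in P\cap\Z^D$. By Hadamard's inequality, their normal vectors $c$ satisfy $\|c\|_\infty\le(s+1)^{(D+1)/2}$. Apply Lemma~\ref{lem:approx} to such a vector, so that $J=O(D\log(s+1))$, and put $w_i=2s\epsilon_i\le9s$.

On $P$ we have $|(a_i-\tau_ia_{i-1})^\top x|\le s\epsilon_i$. Hence, once $a_{i-1}$ is settled on $B$, the maximum of $a_i$ exceeds its maximum over $B_I$ by at most $w_i$. By induction on $i$ and $D-j$, the vector $a_i$ is settled on all branches of depth $j$ at time
\[
D+\sum_{i'=1}^{i}\bigl(1+2\lfloor w_{i'}\rfloor\bigr)+(D-j)(1+18s).
\]
The cases $i=0$ and $j=D$ are immediate, and the other cases follow from the step above. For $i=J$ and $j=0$ this time is $O(Ds)$.
\end{proof}

\section{A polytope that forces a large Chv\'atal rank}\label{sec:core}

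In this section we define the polytope $\Pi$, study integer linear functions on it, and derive a lower bound for every polytope in which it can be embedded. Throughout, $\ell$ is a sufficiently large integer and $K=8\ell$.

\subsection{The polytope $\Pi$}

We begin by choosing primes whose fractions have many digit changes.

\begin{lemma}\label{lem:primes}
There are at least $K^2$ primes $p\in[2^{\ell/4},2^{\ell/2}]$ such that
\begin{equation}\label{eq:good}
\sum_{i=0}^{\ell-1}\|2^iq/p\|_\Z\ge\ell/64\qquad\text{for all integers $q$ not divisible by $p$.}
\end{equation}
\end{lemma}

\begin{proof}
If binary digits $i+1$ and $i+2$ of $\{q/p\}$ differ, then $\|2^iq/p\|_\Z\ge1/4$. So if \eqref{eq:good} fails, the first $\ell$ digits of some $\{q/p\}\neq0$ form a word with fewer than $\ell/16$ changes. There are at most $2\sum_{j\le\ell/16}\binom{\ell}{j}\le2^{0.34\ell+1}$ such words. Fractions in $(0,1)$ with different prime denominators at most $2^{\ell/2}$ differ by more than $2^{-\ell}$, so they give different words. Hence at most $2^{0.34\ell+1}$ primes fail, whereas the interval contains $\Omega(2^{\ell/2}/\ell)$ primes.
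\end{proof}

Let $\cR$ be a set of $R$ \emph{layers}, $1\le R\le K^2$, and assign distinct primes $p_r$ from Lemma~\ref{lem:primes} to the layers. Define
\[
f_{r,i}=\{2^i/p_r\},\qquad b_{r,i}=2f_{r,i}-f_{r,i+1}\in\{0,1\}.
\]
Exactly one number of the form $2^jp_r$ lies in $[2^{\ell-1},2^\ell)$. Write it as $\sum_{i=0}^{\ell-1}\beta_{r,i}2^i$ with $\beta_{r,i}\in\{0,1\}$. Then $\beta_{r,\ell-1}=1$, and
\[
h_r:=\sum_{i=0}^{\ell-1}\beta_{r,i}f_{r,i}
\]
is an integer between $0$ and $\ell-1$.

We need one further polytope, which will serve to defeat semidefinite relaxations. Let $m=\lfloor\ell^{1/3}/2\rfloor$, and consider all $M=8\binom m3\le\ell$ clauses with three literals on $m$ variables. Let $H\subseteq\R^M$ be the convex hull of the incidence vectors of the satisfiable sets of clauses. It contains the origin and all unit vectors.

We work with vectors $v=(\lambda,z,t,\phi)\in\R^{\cR}\times\R^{\cR\times[K]}\times\R^{4\ell}\times\R^M$, and write $z_r=(z_{r,k})_{k\in[K]}$. The set $[K]$ is divided into the blocks $I_i=8i+[8]$ for $0\le i<\ell$.

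\begin{definition}\label{def:Pi}
A 0/1 vector $v$ \emph{lies in layer $r$} if $\lambda_r=1$, and $\lambda_{r'}=0$ and $z_{r'}=0$ for all $r'\ne r$. It is \emph{admissible} if, in addition, there are $\delta\in\{0,1\}$ and $\mu_0,\dots,\mu_{\ell-2},\mu_*\in\{-1,0,1\}$ such that, with $\mu_{-1}=\mu_{\ell-1}=0$,
\begin{align}
z_r(I_i)&=4+2\mu_i-\mu_{i-1}+\mu_*\beta_{r,i}\qquad(0\le i<\ell),\label{eq:z}\\
\one^\top t&=2\ell+\delta-\sum_{i=0}^{\ell-2}\mu_ib_{r,i}-\mu_*h_r,\label{eq:t}\\
\phi&\in\delta H.\label{eq:phi}
\end{align}
The polytope $\Pi=\Pi(\ell,\cR)$ is the convex hull of the admissible vectors.
\end{definition}

The right-hand sides of \eqref{eq:z} and \eqref{eq:t} always lie in $[0,8]$ and $[0,4\ell]$. Thus every choice of $\mu$ and $\delta$ occurs. Multiplying \eqref{eq:z} by $f_{r,i}$, summing, and adding \eqref{eq:t} shows that every admissible vector satisfies
\begin{equation}\label{eq:defect}
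\sum_{r\in\cR}\sum_{i=0}^{\ell-1}f_{r,i}\bigl(z_r(I_i)-4\lambda_r\bigr)+\one^\top t-2\ell=\delta .
\end{equation}
So $\delta$ is an affine function of $v$, and its coefficients have the common denominator $\prod_rp_r$.

Let $v_r$ be the point with $\lambda_r=1$, $z_r=\frac12\one$, $t=\frac12\one$ and all other entries zero. Let $\bar v$ be the average of the points $v_r$. Let $d$ have entry $1/(4\ell)$ in each $t$-coordinate and zeros elsewhere, and put
\[
v(\delta,\phi)=\bar v+\delta d+(0,0,0,\phi).
\]
We claim that
\begin{equation}\label{eq:slice}
v(\delta,\phi)\in\Pi\quad\Longleftrightarrow\quad0\le\delta\le1\ \text{ and }\ \phi\in\delta H .
\end{equation}
The condition on the right is convex in $(\delta,\phi)$, and the left-hand side of \eqref{eq:defect} equals $\delta$ at $v(\delta,\phi)$. This proves necessity. Conversely, averaging admissible vectors with $\mu=0$ gives $v(0,0)$, and also $v(1,\phi)$ for every vertex $\phi$ of $H$.

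\subsection{Integer linear functions on $\Pi$}

For an integer vector $a$, let $g(a)=\max_{v\in\Pi}a^\top(v-\bar v)\ge0$. The next lemma says that an integer vector that changes substantially in direction $d$ is either enormous or has a gap of order $\ell$ at $\bar v$.

\begin{lemma}\label{lem:width}
If $a$ is an integer vector with $\frac12g(a)<|a^\top d|\le\frac12 2^{R\ell/8}$, then $g(a)\ge\ell/768$.
\end{lemma}

\begin{proof}
Let $g_r$ be the maximum of $a^\top(v-v_r)$ over the admissible vectors in layer $r$ with $\delta=0$. Then $g(a)\ge\frac1R\sum_rg_r$. Let the integer $q$ be a median of the coefficients $a_1,\dots,a_{4\ell}$ of $t$.

Fix $r$. Let the integer $A_i$ be a median of the coefficients $a_{r,k}$ of $z_{r,k}$, $k\in I_i$, and put
\begin{gather*}
E=\sum_{i=0}^{\ell-1}\sum_{k\in I_i}|a_{r,k}-A_i|+\sum_{j=1}^{4\ell}|a_j-q|,\\
\Delta_i=2A_i-A_{i+1}-qb_{r,i}\quad(0\le i\le\ell-2),\qquad \Delta_*=\sum_{i=0}^{\ell-1}\beta_{r,i}A_i-qh_r .
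\end{gather*}
For an admissible $v$ in layer $r$ with $\delta=0$, equations \eqref{eq:z} and \eqref{eq:t} give
\[
a^\top(v-v_r)=\sum_{i=0}^{\ell-2}\mu_i\Delta_i+\mu_*\Delta_*+\rho,\qquad|\rho|\le E/2 .
\]
Take $\mu=0$, and place the ones on the larger half of the coefficients in each block and in $t$. Then $\rho=E/2$, so $E\le2g_r$. Next, take for $\mu$ the signs of the numbers $\Delta_i,\Delta_*$. This gives
\begin{equation}\label{eq:Delta}
\Delta:=\sum_{i=0}^{\ell-2}|\Delta_i|+|\Delta_*|\le g_r+E/2\le2g_r .
\end{equation}

We have $|a^\top d-q|\le E/(4\ell)\le g_r/2$ for every $r$, and hence $|a^\top d-q|\le g(a)/2$. The hypothesis now implies $0<|q|<2^{R\ell/8}$. Since $p_r\ge2^{\ell/4}$, fewer than $R/2$ of the primes divide $q$.

Let $r$ be such that $p_r$ does not divide $q$, and put $\eta_i=A_i-qf_{r,i}$. Then $\Delta_i=2\eta_i-\eta_{i+1}$ and $\Delta_*=\sum_i\beta_{r,i}\eta_i$. Solving the recursion yields
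\[
\eta_i=2^{i-\ell+1}\eta_{\ell-1}+\eta_i',\qquad\text{where }\ \eta'_i=\sum_{j=i}^{\ell-2}2^{i-j-1}\Delta_j\ \text{ and }\ \sum_i|\eta'_i|\le\sum_{j=0}^{\ell-2}|\Delta_j| .
\]
Substitute this in $\Delta_*$. The coefficient of $\eta_{\ell-1}$ is at least $\beta_{r,\ell-1}=1$, so $|\eta_{\ell-1}|\le\Delta$. It follows that $\sum_i|\eta_i|\le3\Delta\le6g_r$, by \eqref{eq:Delta}. On the other hand, $|\eta_i|\ge\|2^iq/p_r\|_\Z$ because $A_i$ is an integer. Thus \eqref{eq:good} gives $g_r\ge\ell/384$. This holds for at least half of the layers.
\end{proof}

\subsection{The Chv\'atal rank of polytopes that carry $\Pi$}

For our purpose it is not enough that $\Pi$ is a projection of a face, since CG cuts may use the additional coordinates. We ask that the projection has an affine section with a bounded denominator.

\begin{definition}\label{def:carry}
A 0/1 polytope $T\subseteq\R^D$ \emph{carries} $\Pi$ if there are a face $F$ of $T$ and affine maps $\sigma$ and $\pr$ such that $\sigma(\Pi)\subseteq F$, $\pr(F)\subseteq\Pi$, the map $\pr\circ\sigma$ is the identity on $\Pi$, and $6\sigma$ is integral.
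\end{definition}

In this situation,
\begin{equation}\label{eq:iff}
\sigma(v)\in T\iff v\in\Pi\qquad\text{for all }v\in\Aff(\Pi).
\end{equation}
Indeed, if $\sigma(v)\in T$, then $\sigma(v)\in T\cap\Aff(F)=F$, and so $v=\pr(\sigma(v))\in\Pi$.

We use the following form of the result of Kothari and Lin.

\begin{proposition}[{\cite[Theorem 2.1]{KL}}]\label{prop:KL}
There is $\alpha>0$ such that, for all large $m$, every set $Q\supseteq H$ of size less than $\exp(\alpha m/\log^2m)$ contains a point outside $1.1H$.
\end{proposition}

To see this, note that $Q$ is a semidefinite relaxation of Max 3-SAT on $m$ variables. The cited theorem, with thresholds $0.9$ and $0.99$, gives an instance whose optimum is at most $0.9$ and whose value over $Q$ exceeds $0.99$.

\begin{theorem}\label{thm:lower}
Let $T\subseteq\R^D$ carry $\Pi(\ell,\cR)$, and let $P=S\cap L$ be a relaxation of $T$. Suppose that $S$ has size at most $\exp(\ell^{0.3})$, and that $L$ is defined by inequalities $c^\top x\le h$ with $c\in\Z^D$ and $\|c\|_\infty\le2^{R\ell/16}/(6D)$. Then $P$ has Chv\'atal rank at least $10^{-6}R\ell^2$.
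\end{theorem}

\begin{proof}
Put $\epsilon_0=2^{-R\ell/16}$. We find $u\in\Pi$ such that $\sigma(u-\epsilon_0d)$ lies in $P$, and then follow this point through the rounds.

\emph{The choice of $u$.} Let $Q=\{\phi\ge0:\sigma(v(1,\phi))\in S\}$. By \eqref{eq:slice}, $Q$ contains $H$. Appending $\phi$ as a diagonal block to the matrix variable of $S$ shows that $Q$ has size at most $\exp(\ell^{0.3})+M$. By Proposition~\ref{prop:KL}, there is $\phi\in Q\setminus1.1H$. Let $\theta>1.1$ be the least number with $\phi\in\theta H$, and put
\[
u=v\Bigl(\frac12,\frac{\phi}{2\theta}\Bigr)=\frac12\bar v+\frac12v\Bigl(1,\frac\phi\theta\Bigr)\in\Pi .
\]
By \eqref{eq:slice} and the minimality of $\theta$, we have $u-\epsilon d\notin\Pi$ for all $\epsilon>0$. Since $d=v(1,0)-v(0,0)$, these points lie in $\Aff(\Pi)$, and \eqref{eq:iff} gives
\begin{equation}\label{eq:outside}
\sigma(u-\epsilon d)\notin T\qquad\text{for all }\epsilon>0 .
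\end{equation}
For $\epsilon=\frac12(1-1/\theta)>1/22$, the point $u-\epsilon d$ lies on the segment from $\bar v$ to $v(1,\phi)$. Its image therefore lies in $S$. As $\sigma(u)\in S$, convexity gives $\sigma(u-\epsilon_0d)\in S$.

For $c\in\Z^D$, let $a$ be the integer vector for which $c^\top\sigma(v)-\frac16a^\top v$ is constant, and put $A=-a^\top d$. Because $u$ is the midpoint of $\bar v$ and a point of $\Pi$, we have $\max_{v\in\Pi}a^\top(v-u)\ge g(a)/2$. Together with $\sigma(\Pi)\subseteq T$, this shows that
\begin{equation}\label{eq:safe}
\epsilon A\le g(a)/2\quad\Longrightarrow\quad c^\top\sigma(u-\epsilon d)\le\max_{x\in T}c^\top x .
\end{equation}

\emph{The inequalities of $L$.} Let $c^\top x\le h$ be one of them. The points $\sigma(\bar v)$ and $\sigma(\bar v+d)$ lie in the unit cube, so $|A|\le6D\|c\|_\infty\le1/\epsilon_0$. By Lemma~\ref{lem:width}, either $|A|\le g(a)/2$ or $g(a)\ge\ell/768\ge2$. In both cases $\epsilon_0A\le g(a)/2$, so \eqref{eq:safe} applies. Hence $\sigma(u-\epsilon_0d)\in P$.

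\emph{The rounds.} Put $\gamma=\ell/1536$, $N=\frac122^{R\ell/8}$ and $\epsilon_k=\epsilon_0(1+6/\gamma)^{-k}$. We show by induction that $\sigma(u-\epsilon_kd)\in P^{(k)}$ as long as $\epsilon_kN\ge\gamma$.

Let $c^\top x\le h$ be valid for $P^{(k-1)}$, where $c\in\Z^D$. If $\epsilon_kA\le g(a)/2$, then $\sigma(u-\epsilon_kd)$ satisfies the cut $c^\top x\le\lfloor h\rfloor$ by \eqref{eq:safe}. Otherwise $A\ge\epsilon_kA>g(a)/2$, and Lemma~\ref{lem:width} gives $A>N$ or $g(a)\ge2\gamma$. In both cases $\epsilon_kA\ge\gamma$. Therefore
\[
c^\top\sigma(u-\epsilon_kd)=c^\top\sigma(u-\epsilon_{k-1}d)-\frac{(\epsilon_{k-1}-\epsilon_k)A}{6}\le h-\frac{\epsilon_kA}{\gamma}\le h-1 ,
\]
so the cut is again satisfied. This completes the induction.

For large $\ell$ we have $\epsilon_0N/\gamma\ge2^{R\ell/32}$. Thus $\epsilon_kN\ge\gamma$ holds for all $k\le\frac\gamma6\cdot\frac{R\ell}{32}\ln2$, and this bound exceeds $10^{-6}R\ell^2$. For these $k$ we have $P^{(k)}\ne T$ by \eqref{eq:outside}.
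\end{proof}

\begin{remark}
If $P=L$, one can take $u=\bar v$ in the proof. Proposition~\ref{prop:KL} is then not needed.
\end{remark}

\section{Embedding $\Pi$ in stable set and traveling salesman polytopes}\label{sec:embed}

In this section we show that our polytopes on $O(\ell)$ nodes carry $\Pi$. We use the sets of layers
\[
\cR_2=\{(1,1)\},\qquad\cR_3=[K]\times\{1\},\qquad\cR_4=[K]\times[K],
\]
so that $|\cR_e|=K^{e-2}$. Faces of TSP polytopes have been used before to encode 0/1 polytopes and formulas, see \cite{BS,FMPTW}. Here we need in addition a linear number of nodes and the section $\sigma$.

\subsection{Formulas and their certificates}

All formulas are in conjunctive normal form, and every variable is assumed to occur in a clause. The \emph{length} of a formula is its number of occurrences of literals. A \emph{certificate} is a satisfying assignment together with a choice of one true literal in each clause. We view it as a 0/1 vector with one entry for each variable and one for each occurrence.

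Let $\Phi(\xi,\omega)$ be a formula with \emph{input} variables $\xi$ and \emph{witness} variables $\omega$. It \emph{accepts} $\xi$ if $\Phi(\xi,\omega)$ is true for some $\omega$. In general a witness depends on the input in a nonlinear way. The following lemma removes this dependence on average.

\begin{lemma}\label{lem:six}
Let $\Phi$ have at most three literals per clause. There are a formula $\Psi$, whose variables include $\xi$ and whose length is linear in that of $\Phi$, and an integral affine map $\Gamma$, such that:
\begin{enumerate}
\item the input part of every certificate of $\Psi$ is accepted by $\Phi$;
\item for every accepted $\xi$, there are six certificates of $\Psi$ with input part $\xi$ whose sum is $\Gamma(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $j\in\Z/6\Z$, introduce a copy $\omega^j$ of the witness variables and a variable $w_j$. The formula $\Psi$ consists of the clause $\bigvee_jw_j$ and the clauses $C(\xi,\omega^j)\vee\neg w_j$, for all $j$ and all clauses $C$ of $\Phi$. In a satisfying assignment some $w_j$ is true, and then $\omega^j$ is a witness. This proves the first statement.

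Now let $\Phi(\xi,\omega)$ be true. We define certificates indexed by $i\in\Z/6\Z$. In certificate $i$, only $w_i$ is true among the variables $w_j$, and it is chosen in the clause $\bigvee_jw_j$. Put $\omega^j=\omega$ if $i\in\{j,j+1,j+2\}$, and $\omega^j=\one-\omega$ otherwise.

Consider a clause $C(\xi,\omega^j)\vee\neg w_j$. Between one and three literals of $C$ are true under $(\xi,\omega)$. Choose these in the certificates $j,j+1,j+2$, one in each, starting with certificate $j$. At most three witness literals of $C$ are false under $\omega$. Choose these in the certificates $j+3,j+4,j+5$, one in each. In every remaining certificate choose $\neg w_j$, which is true there.

In the sum of the six certificates, the entries are as follows. An input variable has six times its value, a copied witness variable has $3$, and $w_j$ has $1$. An occurrence of a witness literal or of $w_j$ has $1$. An occurrence of an input literal has the truth value of that literal. An occurrence of $\neg w_j$ has $6$ minus the other entries of its clause. All of these are integral affine functions of $\xi$.
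\end{proof}

We next describe a formula that recognizes admissible vectors. It is too short to contain all the primes, so it reads the data of one prime from its input. For a layer $r$, let $\chi_r\in\{0,1\}^K$ be the word whose part on the block $I_i$ is
\[
(b_{r,i},\ \beta_{r,i},\ [i<h_r],\ 0,0,0,0,0),
\]
where $[i<h_r]$ is $1$ if $i<h_r$ and $0$ otherwise.

The input variables are $t$, $\phi$, variables $\iota_1,\dots,\iota_{2K}$, and \emph{ports} $\pi_{j,\tau,\chi}$ for $j\in[2K]$ and $\tau,\chi\in\{0,1\}$. We call $j$ the \emph{column} of the port. An input has \emph{shape} $(s,s')$ if exactly one port is true in each column of $s+[K]$, no other port is true, and $\iota_i$ is false exactly for $i\in s'+[K]$.

A 0/1 vector $v$ in layer $r=(s,s')$ defines an input $\xi(v)$ of shape $(s,s')$. It has the same $t$ and $\phi$ as $v$, and its true ports are $\pi_{k+s,z_{r,k},\chi_{r,k}}$ for $k\in[K]$. This is the restriction of an integral affine map, namely
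\[
\pi_{j,1,\chi}=\sum z_{r,k},\qquad\pi_{j,0,\chi}=\sum(\lambda_r-z_{r,k}),\qquad\iota_i=1-\sum_{r:\ i-s'\in[K]}\lambda_r ,
\]
where the first two sums run over all $r=(s,s')$ and $k\in[K]$ with $k+s=j$ and $\chi_{r,k}=\chi$.

\begin{lemma}\label{lem:verifier}
For $\cR\in\{\cR_2,\cR_3,\cR_4\}$ there is a formula $\Phi$ of length $O(\ell)$, with at most three literals per clause, such that every accepted input has a shape in $\cR$, and such that for $v$ in any layer, $\xi(v)$ is accepted if and only if $v$ is admissible.
\end{lemma}

\begin{proof}
The witness gives each column a label from a fixed finite set. The label says whether the column lies before, inside or after the interval of true ports. For a column inside, it also records the position in the current block of eight, the partial sum of the bits $\tau$ in that block, the bits $\chi$ of the block, and the values $\mu_{i-1},\mu_i,\mu_*$.

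Consistency of the labels with each other and with the ports is a condition on pairs of consecutive columns. So are the equations \eqref{eq:z}, with $\beta_{r,i}$ read from the bits $\chi$, and the conditions $\mu_{-1}=\mu_{\ell-1}=0$. The false variables $\iota_i$ are forced to form an interval in the same way. Conditions on the first two positions restrict $s$ and $s'$ to the allowed values.

Each block contributes the integer $\mu_ib_{r,i}+\mu_*[i<h_r]\in[-2,2]$ to \eqref{eq:t}, and this integer is determined by its labels. Hence \eqref{eq:t}, and the condition that both intervals have length $K$, prescribe sums of $O(\ell)$ bounded integers. A balanced tree of binary adders computes such a sum with $O(\ell)$ gates. For \eqref{eq:phi}, the witness contains $\delta$ and an assignment to the $m$ variables. We require, for each $j\in[M]$, that $\phi_j=1$ implies both $\delta=1$ and the $j$th clause.

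In total there are $O(\ell)$ conditions, each on a bounded number of variables. With further witness variables, each becomes a bounded number of clauses with at most three literals.
\end{proof}

\subsection{The stable set polytope}

For a single layer, the textbook reduction from satisfiability suffices.

\begin{proposition}\label{prop:stab}
There is a graph $G$ on $O(\ell)$ vertices such that $\STAB(G)$ carries $\Pi(\ell,\cR_2)$.
\end{proposition}

\begin{proof}
Let $r=(1,1)$. Add to the formula of Lemma~\ref{lem:verifier} the unit clauses $\neg\pi_{k+1,\tau,1-\chi_{r,k}}$ for all $k$ and $\tau$. The accepted inputs are then exactly the vectors $\xi(v)$ with $v$ admissible. Apply Lemma~\ref{lem:six} to obtain $\Psi$ and $\Gamma$.

The graph $G$ has a vertex for each literal and a vertex for each occurrence in $\Psi$. Complementary literals are adjacent, the occurrences in a clause form a clique, and each occurrence is adjacent to the complement of its literal. Let $F$ be the face on which the clique inequalities of all variables and all clauses are tight. Its vertices are the certificates of $\Psi$, extended by the values of the negative literals.

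Let $\sigma(v)$ be $\frac16\Gamma(\xi(v))$, extended in the same way. Let $\pr$ set $\lambda_r=1$ and read $z_r$, $t$ and $\phi$ from the input part. The conditions of Definition~\ref{def:carry} follow from Lemma~\ref{lem:six}.
\end{proof}

\subsection{The linear and quadratic traveling salesman polytopes}

We now use the arcs and 2-arcs to distinguish many layers. The gadget for a variable is the standard one, see \cite{Sipser}.

\begin{proposition}\label{prop:tsp}
There is a constant $C$ such that, for all $n\ge C\ell$, the polytopes $\ATSP_n$ and $\STSP_n$ carry $\Pi(\ell,\cR_3)$, and $\QTSP_n$ carries $\Pi(\ell,\cR_4)$.
\end{proposition}

\begin{proof}
We treat $\ATSP_n$ and $\QTSP_n$ together. Let $\Psi$ and $\Gamma$ be obtained from Lemmas~\ref{lem:verifier} and~\ref{lem:six} for the corresponding set $\cR$.

\emph{The digraph.} Each variable $w$ of $\Psi$ receives one \emph{slot} for each of its occurrences. The slot is positive or negative according to the sign of the occurrence. Each port and each $\iota_i$ receives one further positive slot, which we call \emph{special}. If $w$ has $h$ slots, its gadget has the nodes
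\[
o_0,\ u_1,u_1',\ o_1,\ u_2,u_2',\ \dots,\ o_{h-1},\ u_h,u_h',\ o_h .
\]
Consecutive nodes are joined in both directions, except that the arc $u_j\to u'_j$ is omitted if slot $j$ is special. An entry node has arcs to $o_0$ and $o_h$, and an exit node has arcs from $o_0$ and $o_h$. The gadgets are linked in a cycle by an arc from each exit node to the next entry node.

A positive slot has \emph{tail} $u_j$ and \emph{head} $u'_j$, and for a negative slot these roles are reversed. We write $\tail(w)$ and $\head(w)$ for the tail and head of the special slot of $w$. We add a node for each clause, nodes $\rho_k$ for $k\in[K]$, nodes $\nu_i$ for $i\in[2K]$, and the following \emph{external} arcs:
\begin{itemize}
\item for each occurrence, an arc from its tail to its clause node and an arc from that node to its head;
\item $\tail(\iota_i)\to\nu_i\to\head(\iota_i)$ for each $i$;
\item $\tail(\pi)\to\rho_k\to\nu_i\to\head(\pi)$ for all ports $\pi$ and all $k$ and $i$.
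\end{itemize}
There are $O(\ell)$ nodes. We subdivide a linking arc to obtain exactly $n$ nodes. Let $F_0$ be the face formed by the tours that use only arcs of this digraph.

\emph{The tours in $F_0$.} Suppose that a tour goes from the entry node of $w$ to $o_0$. Then it enters $o_h$ from $u_h'$. Since it has no 2-cycle, it goes from $o_h$ to the exit node, and hence from $o_0$ to $u_1$.

Assume that it uses $o_{j-1}\to u_j$, where $j<h$. It passes $o_j$ either as $u'_j\to o_j\to u_{j+1}$ or in the opposite direction. In the latter case both $u_j$ and $u'_j$ would have to be left by external arcs. This is impossible, as only one of them is a tail. By induction, the tour uses $o_{j-1}\to u_j$ and $u'_j\to o_j$ for all $j$. In each slot it then either uses $u_j\to u_j'$, or it leaves $u_j$ and enters $u_j'$ by external arcs. In the second case we call the slot \emph{active}, and it must be positive. We declare $w$ true.

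If the tour goes from the entry node to $o_h$, the mirror argument applies. Only negative slots can be active, and we declare $w$ false.

A special slot is thus active exactly if its variable is true. Each clause node is entered from exactly one active slot, and the tour returns to the same slot, because the head of that slot has no other external arc. So the tour determines a certificate of $\Psi$, whose input has a shape $(s,s')\in\cR$. Similarly, if $\iota_i$ is true, then $\nu_i$ is visited between $\tail(\iota_i)$ and $\head(\iota_i)$.

The remaining external arcs of the tour form three perfect matchings. The first goes from the tails of the true ports to the nodes $\rho_k$. The second goes from these to the nodes $\nu_i$ with $i\in s'+[K]$. The third goes from these to the heads of the true ports.

\emph{The face $F$.} We force all three matchings to preserve the order. The value of each variable of $\Psi$ is an arc variable. Hence $s$ and $s'$ are affine functions on $F_0$, as they are determined by the sums of the indices in the two intervals. Let $j(\pi)$ be the column of $\pi$. By the rearrangement inequality,
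\[
\sum_{\pi,k}j(\pi)\,k\;x(\tail(\pi),\rho_k)\le\sum_{k=1}^Kk(k+s),\qquad\sum_{k,i}k\,i\;x(\rho_k,\nu_i)\le\sum_{k=1}^Kk(k+s')
\]
are valid linear inequalities for $F_0$. Let $F_1$ be the face on which both are tight. Its tours are those in which each $\rho_k$ is entered from column $k+s$ and followed by $\nu_{k+s'}$.

For $r=(s,s')\in\cR$, $k\in[K]$ and $\pi=\pi_{k+s,\tau,\chi}$, define the coordinate
\[
\zeta_{r,k,\tau,\chi}=\begin{cases}x(\tail(\pi),\rho_k)&\text{for }\ATSP_n,\\ y(\tail(\pi),\rho_k,\nu_{k+s'})&\text{for }\QTSP_n.\end{cases}
\]
On $F_1$ it equals $1$ exactly if the shape is $r$ and $\pi$ is true. For $\ATSP_n$ this uses that $s'=1$ in all layers. Thus $\lambda_r:=\sum_{\tau,\chi}\zeta_{r,1,\tau,\chi}$ indicates the shape, and
\[
\sum_{i,\pi}i\,j(\pi)\;x(\nu_i,\head(\pi))\le\sum_{r=(s,s')}\lambda_r\sum_{k=1}^K(k+s)(k+s')
\]
is a valid linear inequality for $F_1$. It is tight exactly if, for all $k$, the tour goes from $\nu_{k+s'}$ back to the true port in column $k+s$. Let $F$ be the face of $F_1$ on which it is tight and on which $\zeta_{r,k,\tau,1-\chi_{r,k}}=0$ for all $r,k,\tau$.

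Define $\pr$ by the above $\lambda$, by $z_{r,k}=\zeta_{r,k,1,\chi_{r,k}}$, and by the values of the variables $t$ and $\phi$. For a tour in $F$, the image $v$ lies in a layer and the input of the certificate is $\xi(v)$. So $v$ is admissible, and $\pr(F)\subseteq\Pi$.

\emph{The section.} Let $v$ be admissible in layer $(s,s')$, and take a certificate with input $\xi(v)$. Traverse the gadgets in their cyclic order, each in the direction given by its variable. Visit each clause node from its chosen slot, and $\nu_i$ from the special slot of $\iota_i$ if $\iota_i$ is true. Visit $\rho_k$ and $\nu_{k+s'}$ from the special slot of the true port in column $k+s$. This is a tour in $F$ that $\pr$ maps to $v$.

Each coordinate of this tour is an integral affine function of $v$ and the certificate. Indeed, an arc that does not meet a node $\rho_k$ or join a node $\nu_i$ to a port has one of the following values: a constant, the value of a literal, the entry of an occurrence, or the difference of the last two. Each 2-arc on a path $\tail(\pi)\to\rho_k\to\nu_i\to\head(\pi)$ has the value $z_{r,k}$, $\lambda_r-z_{r,k}$ or $0$, for the layer $r=(j(\pi)-k,\,i-k)$ if this lies in $\cR$, and the value $0$ otherwise. The arcs of these paths are sums of such values. In any other 2-arc that is used in $F$, one of the two arcs determines the other, so its value is that of an arc.

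Let $\sigma(v)$ be the average of the six tours given by Lemma~\ref{lem:six}. Since the six certificates sum to $\Gamma(\xi(v))$, the map $6\sigma$ is the restriction of an integral affine map. Moreover, $\sigma(v)\in F$ and $\pr(\sigma(v))=v$. This proves the statements for $\ATSP_n$ and $\QTSP_n$.

\emph{The symmetric case.} As in \cite{Karp}, replace each node $i$ of a complete digraph by a path $i^-,i^0,i^+$, and each arc $(i,j)$ by the edge $i^+j^-$. Subdivide one of the paths to obtain exactly $n$ nodes. The tours that use only these edges form a face of $\STSP_n$. This face is a copy of the asymmetric polytope, extended by coordinates that are constant and equal to $0$ or $1$.
\end{proof}

\section{The Chv\'atal rank of linear and semidefinite formulations}\label{sec:main}

We can now prove the main result.

\begin{theorem}\label{thm:main}
There are a constant $\kappa>0$ and graphs $G_n$ on $n$ vertices such that the following holds for all large $n$. Let $(T,e)$ be one of
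\[
(\STAB(G_n),2),\qquad(\ATSP_n,3),\qquad(\STSP_n,3),\qquad(\QTSP_n,4),
\]
and let $P$ be a relaxation of $T$.
\begin{enumerate}
\item The Chv\'atal rank of $P$ is $O(n^e)$.
\item Suppose that $P=S\cap L$, where $S$ has size at most $2^{n^{1/4}}$ and $L$ is defined by any number of inequalities $c^\top x\le h$ with $c$ integer and $\|c\|_\infty\le2^{\kappa n^{e-1}}$. Then the Chv\'atal rank of $P$ is at least $\kappa n^e$.
\end{enumerate}
\end{theorem}

\begin{proof}
In each case $D\le n^{e-1}$, and the coordinates sum to at most $2n$ on $P$. The first statement follows from Theorem~\ref{thm:upper}.

For the second, let $\ell=\lfloor n/C\rfloor$ for a sufficiently large constant $C$. Let $G_n$ be the graph of Proposition~\ref{prop:stab}, padded with isolated vertices. By Propositions~\ref{prop:stab} and~\ref{prop:tsp}, $T$ carries $\Pi(\ell,\cR_e)$, where $R=(8\ell)^{e-2}$. Thus $R\ell=\Theta(n^{e-1})$ and $R\ell^2=\Theta(n^e)$. For small $\kappa$ and large $n$ we have $2^{n^{1/4}}\le\exp(\ell^{0.3})$ and $2^{\kappa n^{e-1}}\le2^{R\ell/16}/(6D)$, so Theorem~\ref{thm:lower} applies.
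\end{proof}

The theorem covers the standard formulations of these problems.

\begin{corollary}
\begin{enumerate}
\item The directed and undirected subtour relaxations, and the semidefinite relaxation of Cvetkovi\'c et al.~\cite{CCK}, have Chv\'atal rank $\Theta(n^3)$.
\item On the complete digraph, the continuous relaxations of the formulations $(ISDP_1)$ and $(ISDP_2)$ of De Meijer and Sotirov~\cite{DMS} have Chv\'atal rank $\Theta(n^4)$.
\item The edge relaxation, the clique relaxation and the theta body of $G_n$ have Chv\'atal rank $\Theta(n^2)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The linear relaxations have coefficients in $\{0,\pm1\}$, and the semidefinite relaxations have polynomial size. The formulation $(ISDP_2)$ has the additional integer variables $x^{(2)}(i,k)=\sum_jy(i,j,k)$. These are integral linear functions of $y$, so eliminating them does not change the rank.
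\end{proof}

\begin{remark}
The polytope $T$ is a relaxation of itself and has rank zero. Hence every description of $\ATSP_n$ or $\STSP_n$ by integer inequalities has a coefficient of absolute value greater than $2^{\kappa n^2}$. The theorem shows that adding all inequalities below this bound, such as all comb inequalities, lowers the rank by at most a constant factor.
\end{remark}

\section{Conclusions}

We have determined the order of the Chv\'atal rank for the linear and quadratic traveling salesman problems, and its worst-case order for the stable set problem. In each case the rank is of the order of the dimension times the number of nodes, see Theorem~\ref{thm:main}. No semidefinite relaxation of size up to $2^{n^{1/4}}$ improves this order. By contrast, $O(n)$ rounds suffice for the TSP when a lift-and-project step is applied in every round~\cite{CD}.

The results concern the number of rounds needed to obtain the entire integer hull. They do not limit the usefulness of low-rank cuts on particular instances, which is documented in \cite{DMS}.

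Two questions remain. The first is the rank of the semidefinite relaxation of the max-cut problem. There the products of all pairs of variables are coordinates, and Lemma~\ref{lem:six} does not control them. The second is how far the rank can be lowered by compact formulations whose auxiliary variables are integer and may appear in the cuts.

\end{document}
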